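\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\id}{\mathrm{id}}

\title{Critical regularity of solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every real number $r\geq 1$ is the critical regularity, on the interval, the circle and the line, of a finitely generated solvable group of derived length three. Such groups even distinguish any two different classes $C^{k,\omega}$, with no restriction on the concave modulus $\omega$. The derived length is optimal: a finitely generated metabelian group of increasing $C^2$ diffeomorphisms of the interval always has a faithful $C^\infty$ action.
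\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The \emph{critical regularity} of a group $G$ on a manifold $M$ is the supremum of the numbers $r$ for which $G$ embeds in $\Diff^r(M)$. Much of the work on this invariant concerns solvable groups acting in dimension one. Finitely generated torsion-free nilpotent groups act faithfully on the interval in class $C^1$, by Farb and Franks \cite{FF}, while nilpotent subgroups of $\Diff^2_+([0,1])$ are abelian, by Plante and Thurston \cite{PT}. The threshold in between was studied by Castro, Jorquera and Navas \cite{CJN}, and has now been determined for all these groups by Escayola and Kleptsyn \cite{EK}. For the Baumslag--Solitar groups, see G\'omez and Rivas \cite{GR}.

In each of these computations the answer is either at most $2$ or infinite. One might expect this of every solvable group. Indeed, Navas \cite{NavasSolv} described the solvable groups of $C^2$ diffeomorphisms of the interval: they are assembled from affine groups by wreath-like constructions, and both ingredients are available in class $C^\infty$.

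Outside the solvable world the situation is known to be different. Kim and Koberda \cite{KK} realized every critical regularity by a finitely generated group, on the interval and the circle. Mann and Wolff \cite{MW} gave another construction, which also covers the line, and Escayola and Nyberg-Brodda \cite{ENB} treated spheres and projective spaces. None of these groups is solvable. The proofs depend on an abundance of elements of small support, or on rigid lattices. Earlier, Tsuboi \cite{TsuboiNS} and Cantwell and Conlon \cite{CCSmooth} had found obstructions to smoothing a \emph{given} action or foliation by a homeomorphism, but such an obstruction says nothing about other actions of the same group.

\subsection{Results}
We determine which critical regularities occur for finitely generated solvable groups: all of them do. To our knowledge, no solvable group with finite critical regularity greater than $2$ was known before.

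\begin{theorem}[Critical regularity]\label{thm:main}
Let $r\geq 1$ be real. There is a finitely generated solvable group $G$ of derived length $3$ such that, for every connected one-manifold $M$, the group $G$ embeds in $\Diff^r(M)$, and no finite index subgroup of $G$ embeds in $\Diff^s(M)$ for any $s>r$.

If $r>1$, there is also such a group that embeds in $\Diff^s(M)$ for all $1\leq s<r$, and has no finite index subgroup that embeds in $\Diff^r(M)$.
\end{theorem}

Our conventions are as follows. A \emph{modulus} is a concave homeomorphism $\omega$ of $[0,\infty)$. For an integer $k\geq1$, a map $f$ is $C^{k,\omega}$ if it is $C^k$ and locally satisfies $|f^{(k)}(x)-f^{(k)}(y)|\leq C\omega(|x-y|)$. For $0<\alpha<1$, the class $C^{k+\alpha}$ corresponds to $\omega(x)=x^\alpha$, and $C^k$ has its usual meaning. The \emph{gauge} of the class $C^{k,\omega}$ is the function
\[ \psi(x)=x^{k-1}\omega(x). \]
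By concavity, $\psi(Kx)\leq K^k\psi(x)$ for all $K\geq 1$.

\subsection*{The groups, and an exact criterion}
The examples are explicit. They are variants of a classical construction of P.~Hall \cite{Hall}.

\begin{definition}
A sequence $\lambda=(\lambda_j)_{j\geq0}$ is \emph{admissible} if it consists of rational numbers decreasing strictly to $1$. Put $\lambda_j=1$ for $j<0$. We let $H(\lambda)$ be the group of permutations of $\Z\times\R$ generated by
\[ t(j,y)=(j+1,y),\qquad a(j,y)=(j,\lambda_jy),\qquad b(j,y)=(j,y+\delta_{j,0}). \]
\end{definition}

This is a subgroup of $\Aff_+(\R)^\Z\rtimes\Z$, so its derived length is at most $3$. It is exactly $3$, because $[a,t]$ and $[a,b]$ act on $\{0\}\times\R$ as a nontrivial homothety and a nontrivial translation.

\begin{theorem}[Embedding criterion]\label{thm:criterion}
Let $\lambda$ be admissible, and let $\psi$ be the gauge of a class $C^{k,\omega}$. The following are equivalent.
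\begin{enumerate}
\item There are $C>0$ and a summable positive sequence $(\ell_j)$ with
\begin{equation}\tag{$*$}\label{star}
\log\lambda_j\leq C\,\psi(\ell_j)\qquad\text{for all } j\geq 0.
\end{equation}
\item $H(\lambda)$ acts faithfully on $\R$ by compactly supported $C^{k,\omega}$ diffeomorphisms.
\item Some finite index subgroup of $H(\lambda)$ embeds in $\Diff^{k,\omega}(M)$, for $M=[0,1]$ or $M=S^1$.
\item Some finite index subgroup of $H(\lambda)^3$ embeds in $\Diff^{k,\omega}(M)$, for some connected one-manifold $M$.
\end{enumerate}
For every real $r>1$ the same holds in class $C^r$, with \textup{(1)} replaced by
\[ \sum_{j\geq0}(\log\lambda_j)^{1/(r-1)}<\infty. \]
\end{theorem}

The obstruction comes from the fact that the relations of $H(\lambda)$ determine infinitely many multipliers of the single diffeomorphism $a$. This rests on the rigidity theorem of Bonatti, Monteverde, Navas and Rivas \cite{BMNR} for affine groups. That theorem was applied to critical regularity in \cite{MW}, together with Sternberg linearization, in order to smooth a conjugacy. Here no conjugacy is needed: we only count fixed points according to their multipliers.

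\subsection*{Application: arbitrary moduli of continuity}
Both \cite{KK} and \cite{MW} also treat classes finer than the H\"older ones. The first requires a gap between the two moduli, and the second requires a modulus for which linearization holds. Neither restriction is necessary, even for solvable groups.

\begin{theorem}[Separation of classes]\label{thm:moduli}
Let $k,l\geq1$ be integers, and let $\mu,\omega$ be moduli. Either every $C^{k,\mu}$ map is $C^{l,\omega}$, or there is a finitely generated solvable group of derived length $3$ which, for every connected one-manifold $M$, embeds in $\Diff^{k,\mu}(M)$ and not in $\Diff^{l,\omega}(M)$.
\end{theorem}

\subsection*{Metabelian groups}
In derived length $2$, the gap between $2$ and $\infty$ does exist.

\begin{theorem}[Smoothing metabelian groups]\label{thm:meta}
A finitely generated metabelian group embeds in $\Diff^2_+([0,1])$ if and only if it embeds in $\Aff_+(\R)^n$ for some $n$. In that case it embeds in $\Diff^\infty_+([0,1])$.
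\end{theorem}

We do not determine which values in $[1,2]$ are taken by metabelian groups.

\section{Multipliers determined by relations}\label{sec:mult}

In this section $M$ is $[0,1]$ or $S^1$. We prove the implication $(3)\Rightarrow(1)$ of Theorem \ref{thm:criterion}, in a form that also applies to unfaithful actions.

For a rational number $\nu>1$, let $A(\nu)$ be the group generated by $a\colon y\mapsto\nu y$ and $b\colon y\mapsto y+1$. We write $b^s$ for the translation by $s\in\Z[\nu^{\pm1}]$. Recall that all periodic points of an orientation preserving homeomorphism of $M$ have the same minimal period.

\begin{proposition}\label{prop:mult}
Let $A(\nu)$ act on $M$ by orientation preserving $C^1$ diffeomorphisms, with $b$ acting as an element of infinite order. Then $a$ has a periodic point $p$, of minimal period $q$ say, such that $(a^q)'(p)=\nu^q$.
\end{proposition}

This is essentially known. Step 1 below goes back to Cantwell and Conlon \cite{CC} and to Guelman and Liousse \cite{GL}, and the conclusion of Step 2 is due to Bonatti, Monteverde, Navas and Rivas \cite{BMNR}. We include a proof of the exact statement that we need.

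\begin{proof}
Write $\nu=m/n$, so that $ab^na^{-1}=b^m$. On the circle, this shows that $b^{m-n}$ has rotation number zero. Replacing $b$ by this power, we may assume that $b$ has a fixed point. Each $b^s$ is a product of commuting conjugates of $b^{\pm1}$, so it also has rotation number zero. For $s\neq0$ it has a nonzero power in common with $b$, whence $\Fix(b^s)=\Fix(b)$. In particular $a$ preserves $\Fix(b)$. Let $J$ be a component of $M\smallsetminus\Fix(b)$.

Let $\Delta(x)=b(x)-x$, the displacement being measured inside the component containing $x$. The ratio $\Delta(bx)/\Delta(x)$ is a value of $b'$ between $x$ and $bx$. Hence, for a fixed integer $e\geq1$, we have $b^e(x)-x\sim e\Delta(x)$ whenever $b'$ tends to $1$ uniformly between $x$ and $b^ex$. We shall combine this with the identity
\begin{equation}\label{eq:rel}
a(b^nx)-a(x)=b^m(ax)-ax .
\end{equation}

\smallskip\noindent\emph{Step 1: $J$ is periodic under $a$.}
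Otherwise the intervals $J_i=a^i(J)$ are pairwise disjoint, so $|J_i|\to0$ as $|i|\to\infty$. By uniform continuity, on $J_i$ we have $b'=1+o(1)$ and $a'=(1+o(1))|J_{i+1}|/|J_i|$. Put
\[ d_i=\sup_{J_i}|\Delta|\,/\,|J_i|\in(0,1]. \]
Then \eqref{eq:rel} gives $d_i/d_{i+1}\to\nu$. So $d_i$ is unbounded as $i\to-\infty$, a contradiction.

Thus $a^q$ preserves $J$, where $q$ is the minimal period of the periodic points of $a$. Replacing $(a,\nu,m,n)$ by their $q$-th powers, we assume $q=1$. We regard $\overline J$ as a compact interval, oriented so that $\Delta>0$ on $J$. Then $b^s(x)$ increases with $s$ for each $x\in J$, and tends to the endpoints of $J$ as $s\to\pm\infty$.

\smallskip\noindent\emph{Step 2: the multiplier.}
Fix $x\in J$. The point $a(b^sx)=b^{\nu s}(ax)$ lies to the right of $b^sx$ for $s\gg0$, and to its left for $s\ll0$. So $a$ has a fixed point $p\in J$.

The relation $ab^na^{-1}=b^m$ forces $b'=1$ at the right endpoint of $J$. As $x$ tends to this endpoint, we obtain
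\begin{equation}\label{eq:asym}
a'(x)\sim \nu\,\frac{\Delta(ax)}{\Delta(x)},\qquad
\int_x^{bx}\frac{dy}{\Delta(y)}\longrightarrow 1,
\end{equation}
the first from \eqref{eq:rel} and the second because $\Delta'\to0$. Let $K=[bp,b^2p]$. Since $a^i(bp)=b^{\nu^i}p$, the intervals $a^i(K)$ converge to the right endpoint of $J$. Multiplying the first estimate along orbits gives
\[ \frac{(a^N)'(x)}{\Delta(a^Nx)}=\nu^Ne^{o(N)}\qquad\text{uniformly for }x\in K. \]
Integrate this over $K_N=[bp,b^{1+\nu^{-N}}p]\subset K$. The interval $a^N(K_N)$ has the form $[x,bx]$, so by \eqref{eq:asym} the integral tends to $1$. Therefore $|K_N|=\nu^{-N}e^{o(N)}$.

Now $b^{-1}(K_N)=[p,x_N]$, where $x_N=a^{-N}(bp)$. Hence $x_N-p=\nu^{-N}e^{o(N)}$. In particular $x_N\to p$, so $(x_N-p)/(x_{N+1}-p)$ tends to $a'(p)$. It follows that $a'(p)=\nu$.
\end{proof}

A regular diffeomorphism cannot have many fixed points with multiplier far from $1$. The following lemma quantifies this by means of Rolle's theorem, much as in the displacement estimates of \cite{KK}.

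\begin{lemma}\label{lem:rolle}
Let $f\in\Diff^{k,\omega}_+(M)$, and let $p_0,p_1,\dots$ be distinct fixed points of $f$. There are $C>0$ and a summable sequence $\ell_j\geq0$ with $|f'(p_j)-1|=C\psi(\ell_j)$ for all $j$.
\end{lemma}

\begin{proof}
Cutting the circle at a fixed point, we may assume $M=[0,1]$. Let $g=f-\id$. Choose $C$ with $|g^{(k)}(x)-g^{(k)}(y)|\leq C\omega(|x-y|)$ and $|g'|\leq C\psi(1)$, and set $\ell(x)=\psi^{-1}(|g'(x)|/C)\leq1$.

Suppose an interval $I$ contains $k+1$ zeros of $g$. Then each of $g',\dots,g^{(k)}$ vanishes somewhere in $I$. So $|g^{(k)}|\leq C\omega(|I|)$ on $I$, and $k-1$ integrations give $|g'|\leq C\psi(|I|)$. In other words, $\ell\leq|I|$ on $I$.

For any zeros $x_1<\dots<x_N$ of $g$, we deduce that $\ell(x_i)\leq x_{i+k}-x_i$ whenever $i\leq N-k$. Hence $\sum_i\ell(x_i)\leq 2k$, and we can take $\ell_j=\ell(p_j)$.
\end{proof}

We return to the generators $t,a,b$ of $H(\lambda)$.

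\begin{proposition}\label{prop:obstruction}
Suppose that condition \textup{(1)} of Theorem \ref{thm:criterion} fails. Let $H'$ be a finite index subgroup of $H(\lambda)$ acting on $M$ by $C^{k,\omega}$ diffeomorphisms. Then every power of $b$ that lies in $H'$ acts with finite order.
\end{proposition}

\begin{proof}
Choose $N\geq1$ such that $t^N,a^N,b^N$ lie in $H'$ and preserve orientation. Suppose that $b^N$ acts with infinite order. Then so does $\beta_j=t^{Nj}b^Nt^{-Nj}$, for every $j\geq0$. The elements $a^N$ and $\beta_j$ are standard generators of a copy of $A(\lambda_{Nj}^N)$.

By Proposition \ref{prop:mult}, $a^N$ has periodic points. Let $q$ be their common minimal period. The same proposition gives, for every $j\geq 0$, a fixed point $p_j$ of $a^{Nq}$ with multiplier $\lambda_{Nj}^{Nq}$. These multipliers are distinct, so the points $p_j$ are distinct. By Lemma \ref{lem:rolle},
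\[ \log\lambda_{Nj}\leq\lambda_{Nj}^{Nq}-1= C\psi(\ell_j) \]
for a summable sequence $(\ell_j)$. As $\lambda$ is decreasing, $\log\lambda_i\leq C\psi(\ell_{\lfloor i/N\rfloor})$ for all $i\geq0$. This is condition (1), a contradiction.
\end{proof}

\section{Construction of the actions}\label{sec:construction}

This section proves $(1)\Rightarrow(2)$ in Theorem \ref{thm:criterion}. Write $u_j=\log\lambda_j$. After replacing $\ell_j$ by $\psi^{-1}(u_j/C)$ in \eqref{star}, we may assume that $(\ell_j)$ is decreasing.

We first find a smooth diffeomorphism whose fundamental domains have lengths at least comparable to $\ell_j$.

\begin{lemma}\label{lem:speed}
There is a smooth, positive, integrable function $L$ on $\R$ with the following properties.
\begin{enumerate}
\item $L(j)\geq\ell_j/5$ for all integers $j\geq1$.
\item $|L^{(m)}(\tau)|\leq(m+1)!\,(1+\tau^2)^{-m/2}L(\tau)$ for all $m\geq0$.
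\item Let $h(\tau)=\int_{-\infty}^\tau L$. The vector field $h_*\partial_\tau$ on the bounded interval $h(\R)$, extended by zero, is smooth on $\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $c_n=2^n\ell_{2^n}+(n+1)^{-2}$ are summable, by Cauchy's condensation test. Put
\[ L(\tau)=\sum_{n\geq0}\frac{c_n2^n}{4^n+\tau^2}. \]
Its integral is $\pi\sum c_n$. Property (2) holds for each term, by the Leibniz rule applied to $(\tau+i2^n)^{-1}(\tau-i2^n)^{-1}$, and hence for the sum.

For $2^n\leq|\tau|\leq2^{n+1}$ we have $L(\tau)\geq 2^{-n}c_n/5$. This gives (1). Together with $4^n+\tau^2\geq2^{n+1}|\tau|$, it also gives a constant $B$ such that
\[ \frac{1}{B|\tau|\log^2|\tau|}\leq L(\tau)\leq\frac{B}{|\tau|}\qquad\text{for }|\tau|\geq2. \]

The vector field in (3) is $X\partial_x$, where $X\circ h=L$. Thus $X^{(m)}\circ h=(L^{-1}\partial_\tau)^mL$. By induction, this is $L^{1-m}$ times a linear combination of products $\prod_i(L^{(m_i)}/L)$ with $\sum m_i=m$. By (2) it is
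\[ O\bigl(L\cdot(|\tau|L)^{-m}\bigr)=O\bigl(|\tau|^{-1}\log^{2m}|\tau|\bigr). \]
So $X$ and all its derivatives tend to zero at the ends of $h(\R)$, which proves (3).
\end{proof}

Next we recall the usual way of flattening the affine group, due to Muller and Tsuboi (see \cite{TsuboiFlat}). Let $\theta\colon\R\to(0,1)$ be an increasing diffeomorphism equal to $1/\log\log|y|$ near $-\infty$, and to $1-1/\log\log y$ near $+\infty$. Near $0$, the fields $\theta_*(y\partial_y)$ and $\theta_*\partial_y$ are
\[ -x^2e^{-1/x}\,\partial_x\qquad\text{and}\qquad x^2e^{-1/x}e^{-e^{1/x}}\,\partial_x, \]
and the formulas near $1$ are symmetric. So $\theta$ conjugates $\Aff_+(\R)$ to a group of smooth diffeomorphisms of $[0,1]$, infinitely tangent to the identity at the endpoints. Let $(D^u)$ be the smooth flow on $[0,1]$ corresponding to $y\mapsto e^uy$.

\begin{proof}[Proof of $(1)\Rightarrow(2)$]
Embed $\Z\times\R$ in $\R$ by $(j,y)\mapsto h(j+\theta(y))$. The action of $H(\lambda)$ extends to a faithful action by homeomorphisms of $\R$, trivial outside $h(\R)$. The generator $t$ is the time-one map of $h_*\partial_\tau$, so it is smooth. The generator $b$ is smooth by the choice of $\theta$. It remains to study $a$.

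Let $I_j=h([j,j+1])$. By Lemma \ref{lem:speed}(2), the maps
\[ \xi_j(\sigma)=\frac{h(j+\sigma)-h(j)}{L(j)},\qquad\sigma\in[0,1], \]
are bounded in every $C^m$ norm and have derivative bounded away from zero, uniformly in $j$. In particular $|I_j|$ is comparable to $L(j)$. By \eqref{star} and Lemma \ref{lem:speed}(1), we get $u_j=O(\psi(|I_j|))$.

On $I_j$, the map $a$ is conjugate to $\xi_jD^{u_j}\xi_j^{-1}$ by an affine map of ratio $L(j)$. The latter diffeomorphism is at distance $O(u_j)$ from the identity in each $C^m$ norm. So $g=a-\id$ satisfies
\begin{equation}\label{eq:bounds}
\sup_{I_j}|g^{(m)}|\leq C_m\,|I_j|^{k-m}\,\omega(|I_j|),
\end{equation}
with $C_m$ independent of $j$. Moreover $g$ vanishes to infinite order at the endpoints of each $I_j$, and vanishes outside these intervals.

For $m\leq k$, the bound \eqref{eq:bounds} tends to zero as $j\to\infty$. Hence $a$ is a $C^k$ diffeomorphism of $\R$. For $x,y\in I_j$, the case $m=k+1$ and the concavity of $\omega$ give
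\[ |g^{(k)}(x)-g^{(k)}(y)|\leq C_{k+1}\,|x-y|\,\frac{\omega(|I_j|)}{|I_j|}\leq C_{k+1}\,\omega(|x-y|). \]
If $x$ and $y$ do not lie in a common $I_j$, we compare each of them with the nearest zero of $g^{(k)}$ between them, and obtain the same inequality with twice the constant. So $a$ is of class $C^{k,\omega}$.
\end{proof}

\section{Groups acting on the line}\label{sec:line}

On the line, $H(\lambda)$ always acts smoothly, with $t$ a translation. We use commuting copies of the group to recover compactness.

We need a standard fact (see \cite[Section 2.1]{NavasBook}). Let a finitely generated group act on an open interval by increasing homeomorphisms, with no global fixed point. Then every nonempty closed invariant set contains a minimal one. Moreover, either there is a closed discrete orbit, or the minimal set is unique.

\begin{proposition}\label{prop:line}
If condition \textup{(1)} of Theorem \ref{thm:criterion} fails, then no finite index subgroup of $H(\lambda)^3$ embeds in $\Diff^{k,\omega}(\R)$.
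\end{proposition}

\begin{proof}
Otherwise there is a faithful, orientation preserving action of a product $H_1\times H_2\times H_3$ of finite index subgroups of $H(\lambda)$. Each $H_i$ is finitely generated, and contains positive powers $a_i,b_i$ of $a,b$.

Let $U_i$ be a component of $\R\smallsetminus\Fix(H_i)$ on which $b_i$ is nontrivial. By Proposition \ref{prop:obstruction}, $U_i$ is unbounded. So two of these intervals, say $U_1$ and $U_2$, contain a neighborhood of the same end of $\R$. The group $H_2$ permutes the components of $\R\smallsetminus\Fix(H_1)$. Hence it preserves $U_1$, and fixes its finite endpoint if there is one. Thus $U_2\subset U_1$, and by symmetry $U_1=U_2$. Call this interval $U$.

We claim that $H_1$ or $H_2$ contains an element with no fixed point in $U$. If $H_2$ has a closed discrete orbit in $U$, any element moving a point of this orbit will do. Otherwise $H_2$ has a unique minimal set $Z\subset U$. The fixed set in $U$ of an element of $H_1$ is closed and $H_2$-invariant, so it is empty or contains $Z$. Since $H_1$ has no global fixed point in $U$, the claim follows.

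By symmetry, suppose that $s\in H_2$ has no fixed point in $U$. Then $H_1$ acts in class $C^{k,\omega}$ on the circle $U/\langle s\rangle$. By Proposition \ref{prop:obstruction}, some positive power of $b_1$ agrees on $U$ with a power of $s$, and so commutes with $a_1$ there. But $a_1b_1^na_1^{-1}=b_1^m$ for some $m>n>0$. Therefore $b_1$ has finite order on $U$, so it is trivial on $U$. This contradicts the choice of $U_1$.
\end{proof}

\section{Proofs of Theorems \ref{thm:criterion}, \ref{thm:main} and \ref{thm:moduli}}

We begin with two elementary observations.

\begin{itemize}
\item[(a)] If $x_j$ and $y_j$ are positive sequences tending to zero, there is a modulus with $\omega(x_j)\geq y_j$ for all $j$. Indeed, for each $\varepsilon>0$ there is $K_\varepsilon\geq0$ with $y_j\leq\varepsilon+K_\varepsilon x_j$ for all $j$, and we can take $\omega(x)=x+\inf_\varepsilon(\varepsilon+K_\varepsilon x)$.
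\item[(b)] If $w_j$ is positive, nonincreasing and tends to zero, there is an admissible $\lambda$ with $w_j<\log\lambda_j<2w_j$. It is obtained by choosing the $\lambda_j$ one after another.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
We proved $(1)\Rightarrow(2)$ in Section \ref{sec:construction}. Condition (2) implies (3) and (4), for every $M$, by placing copies of the action in disjoint intervals. Proposition \ref{prop:obstruction} gives $(3)\Rightarrow(1)$, and also $(4)\Rightarrow(1)$ when $M=S^1$. The interior of any other connected one-manifold is a line, and then Proposition \ref{prop:line} applies.

Now consider the class $C^r$. If $r$ is not an integer, the gauge is $x^{r-1}$, and (1) is the stated summability condition. Suppose that $r=k\geq2$ is an integer. A $C^k$ map is $C^{k-1,\omega}$ for $\omega(x)=x$. This class has gauge $x^{k-1}$, so the condition is necessary. Conversely, suppose that $v_j=(\log\lambda_j)^{1/(k-1)}$ is summable. Choose a summable sequence $\ell_j$ with $v_j/\ell_j\to0$. By (a) there is a modulus with $\omega(\ell_j)\geq(v_j/\ell_j)^{k-1}$. Then \eqref{star} holds for $C^{k,\omega}$, which is contained in $C^k$.
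\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $G=H(\lambda)^3$, where $\lambda$ is given by (b), and apply Theorem \ref{thm:criterion}.

For $r>1$, let $w_j=\bigl((j+2)\log^2(j+2)\bigr)^{1-r}$. For $s>1$, the series $\sum w_j^{1/(s-1)}$ converges if and only if $s\leq r$. This proves the first assertion. For the second, let $w_j=(j+2)^{1-r}$. The series now converges if and only if $s<r$.

For $r=1$, let $w_j=1/\log(j+2)$. The series diverges for every $s>1$. On the other hand, (a) provides a modulus with $\omega(2^{-j})\geq\log\lambda_j$. So $G$ acts faithfully in class $C^{1,\omega}$, and in particular in class $C^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moduli}]
Let $\varphi$ and $\psi$ be the gauges of $C^{k,\mu}$ and $C^{l,\omega}$. Suppose first that $\varphi/\psi$ is bounded near $0$. Near $0$, a modulus is bounded below by a positive multiple of $x$, so $k\geq l$. Then either $k>l$, or $k=l$ and $\mu=O(\omega)$. In both cases every $C^{k,\mu}$ map is $C^{l,\omega}$.

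Otherwise, choose a decreasing sequence $0<x_n\leq2^{-n}$, for $n\geq1$, with
\[ \varphi(x_n)\geq n\,2^{ln}\psi(x_n)\geq n\,\psi(2^nx_n). \]
Let $(\ell_j)$ be the nonincreasing sequence in which $x_n$ appears $\lceil2^{-n}/x_n\rceil$ times. It is summable. Apply (b) with $w_j=\varphi(\ell_j)$. By Theorem \ref{thm:criterion}, $H(\lambda)^3$ embeds in $\Diff^{k,\mu}(M)$.

Suppose that $\log\lambda_j\leq C\psi(\ell'_j)$ for all $j$. If $\ell_j=x_n$ and $n\geq C$, then $\ell'_j\geq2^nx_n$. So each such $n$ contributes at least $1$ to $\sum\ell'_j$, and this series diverges. By Theorem \ref{thm:criterion}, $H(\lambda)^3$ does not embed in $\Diff^{l,\omega}(M)$.
\end{proof}

\section{Proof of Theorem \ref{thm:meta}: metabelian groups}

We use two classical results. The first is due to Kopell and Szekeres (see \cite[Section 4.1]{NavasBook}). If $f$ is a $C^2$ diffeomorphism of $[0,1)$ with no interior fixed point, then its centralizer in $\Diff^1_+([0,1))$ is a one-parameter group acting simply transitively on $(0,1)$. We call it the \emph{flow} of $f$. The second is Denjoy's theorem. A circle homeomorphism that is piecewise a $C^2$ diffeomorphism, and has irrational rotation number, is minimal (see \cite[Chapter VI]{Herman}).

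\begin{lemma}\label{lem:abelian}
Let $N\subset\Diff^2_+([0,1])$ be an abelian group, and let $J$ be a component of the complement of $\Fix(N)$. Then some $f\in N$ has no fixed point in $J$, and $N$ acts on $J$ through the flow of $f$.
\end{lemma}

\begin{proof}
Take $f\in N$ and a component $J'\subset J$ of the complement of $\Fix(f)$. Suppose that $g\in N$ does not preserve $J'$. Then $\overline{J'}$ lies in a component $J''$ of the complement of $\Fix(g)$. The map $f$ has a fixed point in $J''$, so it preserves $J''$ and acts there through the flow of $g$. Having a fixed point, it is trivial on $J''$, which is absurd. So $N$ preserves $J'$, and $J'=J$.
\end{proof}

The dynamical dichotomy in the next proof is the metabelian case of the classification of Navas \cite{NavasSolv}. We go through it because we need to identify the module that appears.

\begin{proposition}\label{prop:affine}
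Let $G\subset\Diff^2_+([0,1])$ be finitely generated and metabelian, with no global fixed point in $(0,1)$. Then $G$ is isomorphic to a subgroup of $\Aff_+(\R)$.
\end{proposition}

\begin{proof}
If $G$ is abelian, it is free abelian and embeds in $\R$. So assume that $N=[G,G]$ is nontrivial, and let $Z=\Fix(N)\cap(0,1)$.

Suppose first that $Z$ is empty. By Lemma \ref{lem:abelian}, $N$ lies in a flow, which is then the centralizer of $N$. So $G$ normalizes this flow, and acts by affine maps in its time coordinate.

Suppose now that $Z$ is nonempty. It is a proper closed invariant subset of $(0,1)$, on which $G$ acts through an abelian quotient. Every $G$-orbit in $(0,1)$ accumulates at $0$ and $1$. Let $Z_0\subset Z$ be a minimal set, and let $K$ be the kernel of the action on $Z_0$.

\smallskip\noindent\emph{Step 1: $G/K$ is infinite cyclic.}
We first check that an element $g$ with a fixed point in $(0,1)$ belongs to $K$. Such an element fixes a point of $Z$, namely its fixed point or an endpoint of the gap of $Z$ containing it. By commutativity it fixes the $G$-orbit of that point. So $\Fix(g)$ accumulates at $0$ and $1$, and the iterates under $g$ of a point of $Z_0$ converge to a fixed point in $Z_0$. By commutativity and minimality, $g\in K$. In particular $G/K$ is a nontrivial, finitely generated, torsion-free abelian group.

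Choose $t\in G\smallsetminus K$ and $x\in Z_0$ with $tx>x$, and let $I=[x,tx]$. For $g\in G$ we have $gtx=tgx$. So $g|_I$ extends to a homeomorphism of $(0,1)$ commuting with $t$, and this extension agrees with $g$ on $Z_0$. It induces a piecewise $C^2$ homeomorphism of the circle $(0,1)/\langle t\rangle$, preserving the proper closed set $Z_0/\langle t\rangle$. By Denjoy's theorem its rotation number is rational, so it has a periodic point in this set. Hence $t^{-p}g^q\in K$ for some $p\in\Z$ and $q\geq1$. Thus $G/K$ has rank one. We take $t$ to represent a generator, so that $G=K\rtimes\langle t\rangle$.

\smallskip\noindent\emph{Step 2: $K$ is abelian.}
Let $g\in K$. It fixes the endpoints of each interval $t^j(I)$, so $g'$ tends to $1$ uniformly on $t^j(I)$ as $|j|\to\infty$. These intervals have disjoint interiors and $\log t'$ is Lipschitz, so the oscillation of $\log(t^j)'$ on $I$ is bounded independently of $j$. It follows that
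\begin{equation}\label{eq:limit}
t^{-j}gt^j\longrightarrow\id\qquad\text{as }|j|\to\infty,
\end{equation}
uniformly on $I$, and hence on compact subsets of $(0,1)$. So $g$ is a limit of the commutators $gt^{-j}g^{-1}t^j\in N$. Since $N$ is abelian, so is $K$.

\smallskip\noindent\emph{Step 3: the module $K$.}
Conjugation by $t$ makes $K$ a finitely generated $\Z[t^{\pm1}]$-module. We show that it is torsion-free. Let $g\in K$ be annihilated by a nonzero Laurent polynomial, and let $J$ be a component of the complement of $\Fix(K)$. By Lemma \ref{lem:abelian}, $K$ acts on $J$ through a flow. Let $\sigma\colon K\to\R$ be the time homomorphism.

The sequence $\sigma(t^{-j}gt^j)$, for $j\in\Z$, satisfies a linear recurrence, so its shifts span a finite dimensional complex vector space. By \eqref{eq:limit}, every element of this space tends to zero in both directions. If the space were nonzero, it would contain an eigenvector of the shift. That is a nonzero geometric sequence, which cannot tend to zero in both directions. So $\sigma(g)=0$. This holds for every $J$, and hence $g=\id$.

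Being finitely generated and torsion-free, $K$ embeds in a free $\Z[t^{\pm1}]$-module of finite rank. Such a module embeds in $\R$, with $t$ acting as multiplication by a positive transcendental number. This embeds $G$ in $\Aff_+(\R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meta}]
The group $\Aff_+(\R)^n$ embeds in $\Diff^\infty_+([0,1])$, by placing $n$ copies of the flattened action of Section \ref{sec:construction} side by side.

Conversely, let $G\subset\Diff^2_+([0,1])$ be finitely generated and metabelian. Apply Proposition \ref{prop:affine} to each component of the complement of $\Fix(G)$. We find that every nontrivial element of $G$ survives under some homomorphism to $\Aff_+(\R)$.

The set of all such homomorphisms is semialgebraic, so it is a finite union of connected real analytic manifolds $R_1,\dots,R_n$. For $g\in G$, the equation $\rho(g)=\id$ holds either on all of $R_i$ or on a nowhere dense closed subset. By Baire's theorem there is $\rho_i\in R_i$ whose kernel is contained in the kernel of every element of $R_i$. Then $(\rho_1,\dots,\rho_n)$ embeds $G$ in $\Aff_+(\R)^n$.
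\end{proof}

\end{document}
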